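\documentclass[leqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\En}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lap}{\lessapprox}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\nn}{\mathsf{n}}
\newcommand{\nb}{\overline{\mathsf{n}}}
\newcommand{\da}{\mathsf{a}}

\begin{document}

\title{The error term in the first moment of Sali\'e sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

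\begin{abstract}
We prove that the sum of the normalized Sali\'e sums over the moduli $c\le X$ in a fixed arithmetic progression equals $CX+O(X^{15/23+\eps})$. Louvel obtained this formula with the exponent $3/4$, and the standard spectral method gives $2/3$. The same estimate holds for Weyl sums over the roots of a quadratic congruence. The proof transforms the pair correlation of the roots into a bilinear form with an analytic phase, which is estimated by means of additive energy and decoupling.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Fix non-zero integers $m$ and $n$, and write $e(z)=\exp(2\pi iz)$. The Sali\'e sum of odd modulus $c$ is
\[
K_2(m,n;c)=\sum_{x\bar x\equiv1\ (c)}\Big(\frac xc\Big)e\Big(\frac{mx+n\bar x}{c}\Big).
\]
Let $\epsilon_c$ be $1$ or $i$ according as $c\equiv1$ or $3\pmod 4$. The numbers $\overline{\epsilon_c}K_2(m,n;c)/\sqrt c$ are real and of size $O(c^\eps)$. This paper is about their mean value.

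Let $D$ and $f$ be odd and coprime, and let $\chi$ be an even primitive character modulo $f$. Louvel \cite[Theorem 1.1]{Lo} proved that
\begin{equation}\label{eq:louvel}
\sum_{\substack{c\le X,\ c\text{ odd}\\ c\equiv0\ (D)}}\frac{K_2(m,n;c)}{\sqrt c}\,\overline{\epsilon_c}\,\chi(c)=CX+O(X^{3/4+\eps}),
\end{equation}
and he computed $C$ from the Fourier coefficients of theta series.

Error terms of this kind have mostly been studied for Weyl sums over the roots of a quadratic congruence, to which Sali\'e sums reduce. For irreducible quadratics the exponent $3/4$ is due to Hooley \cite{Ho}. For reducible ones, Dartyge and Martin \cite{DM} obtained a main term, with the exponent $4/5$ in general and $3/4$ under a coprimality condition. Spectral theory, brought to the problem by Bykovskii \cite{By} and Hejhal \cite{He}, leads to the exponent $2/3$. So does the Kuznetsov formula of half-integral weight; see Andersen and Duke \cite[Theorems 1.3 and 2.2]{AD} for versions that are uniform in the parameters.

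The exponent $2/3$ corresponds to the exponent $1/6$ in Kuznetsov's bound for sums of Kloosterman sums \cite{Ku}. The obstacle to lowering it is discussed by Sarnak and Tsimerman \cite{ST}, and for classical Kloosterman sums Sono \cite{So} has recently gained a power of $\log X$. For Sali\'e sums we gain a power of $X$.

\begin{thm}\label{thm:main}
Let $m,n$ be non-zero integers and let $\chi$ be any periodic function on $\Z$. There is a constant $C$, equal to zero unless $mn$ is a square, such that for every $\eps>0$
\[
\sum_{\substack{c\le X\\ c\text{ odd}}}\frac{K_2(m,n;c)}{\sqrt c}\,\overline{\epsilon_c}\,\chi(c)=CX+O\big(X^{15/23+\eps}\big).
\]
In particular, \eqref{eq:louvel} holds with the error term $O(X^{15/23+\eps})$.
\end{thm}

Here $15/23=2/3-1/69$. In Kuznetsov's normalization, where the sum of modulus $c$ is divided by $c$, the exponent $1/6$ is replaced by $7/46$. We deduce Theorem \ref{thm:main} from the following statement, which also sharpens the error term of \cite[Corollary 1.2]{Lo}.

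\begin{thm}\label{thm:weyl}
Let $\Delta\ne0$ and $q\ge1$ be integers, let $h\in q^{-1}\Z$ be non-zero, and let $\omega$ be a function on $(\Z/q\Z)^3$. There is a constant $C$, equal to zero unless $\Delta$ is a square, such that for every $\eps>0$
\[
\sum_{c\le X}\ \sum_{\substack{y\ (qc)\\ y^2\equiv\Delta\ (c)}}\omega\Big(c,y,\frac{y^2-\Delta}{c}\Big)e\Big(\frac{hy}{c}\Big)=CX+O\big(X^{15/23+\eps}\big).
\]
\end{thm}

The proof goes as follows. We split the cut-off $c\le X$ into smooth pieces, concentrated on intervals of length $X/T$. Up to a factor $X^\eps$, such a piece is bounded trivially by $X/T$, and by $(XT)^{1/2}$ through the $L^2$-norm of a Poincar\'e series. The two bounds meet at $T=X^{1/3}$, and we have to improve them for $X^{7/23}<T<X^{8/23}$.

In this range we embed $h$ in a family of $TX^{7/23}$ frequencies. This is fewer than the $T^2$ frequencies for which the spectral large sieve is sharp. The mean square over the family is a pair correlation of the roots $y/c$, and it unfolds to a count of lattice points in very small parallelograms. Poisson summation turns the count into a bilinear form in two roots of smaller modulus, with a phase proportional to
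\[
\frac{c^{-1/2}\pm c'^{-1/2}}{y/c-y'/c'}.
\]
H\"older's inequality bounds this form by the additive energy of the points $(y/c,c^{-1/2})$ with $y/c$ in a short interval. Under the modular group, the configurations attached to different intervals are essentially projective images of one another. We show that the energy of any well-spaced planar set is small on average over such images (Theorem \ref{thm:energy}).

Several ingredients come from earlier work. The use of Poincar\'e series in Section \ref{sec:smooth} follows \cite{By,DFI,To}. The pair correlation of the roots, over long ranges of moduli, was determined by Marklof and Welsh \cite{MW}. The passage from a bilinear form to a spacing problem is that of Bombieri and Iwaniec \cite{BI}, into which Bourgain \cite{Bo} introduced decoupling. Our bilinear estimate is a kind of fractal uncertainty principle. In that subject additive energy was used by Dyatlov and Zahl \cite{DZ}, and the non-linearity of M\"obius maps by Bourgain and Dyatlov \cite{BDy}.

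\begin{rem}
The analogue of the Linnik--Selberg conjecture predicts the error term $O(X^{1/2+\eps})$ in both theorems. We do not reach it, and our argument gives nothing new for the pieces with $T\le X^{7/23}$.
\end{rem}

\noindent{\it Notations.} Implied constants may depend on $\Delta,q,h,\omega,\eps$ and on finitely many derivatives of the smooth functions involved. We write $A\lap B$ or $A=\tO(B)$ for $A\ll X^{O(\eps)}B$. Throughout, $X$ is large and
\[
R=X^{1/2},\qquad \delta=X^{2/23},\qquad Z=\delta^{7/2}=X^{7/23}.
\]
We put $G=SL_2(\R)$, $\Gamma=SL_2(\Z)$, $e_1=\binom10$,
\[
\nn(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad
\da(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\quad
\nb(\sigma)=\begin{pmatrix}1&0\\ \sigma&1\end{pmatrix},
\]
and $\Gamma_\infty=\nn(\Z)$. The Haar measure on $G$ is $dv\,dx$, where $v=ge_1$ and $x$ is the parameter on the coset $g\nn(\R)$.

\section{Sali\'e sums and quadratic forms}\label{sec:forms}

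For $(n,c)=1$ the next lemma is Sali\'e's evaluation, and the proof extends that of \cite[Lemma 12.4]{IK}.

\begin{lemma}\label{lem:salie}
Let $c$ be odd, $g=(n,c)$, $c=gc'$ and $n=gn'$. Put $\mathcal G(k)=\sum_{x\,(g)}(\frac xg)e(xk/g)$. Then
\[
K_2(m,n;c)=\epsilon_{c'}\sqrt{c'}\Big(\frac{n'}{c'}\Big)\sum_{\substack{z\ (c')\\ nz^2\equiv m\ (c')}}\mathcal G\Big(\frac{m-nz^2}{c'}\Big)e\Big(\frac{2n'z}{c'}\Big).
\]
\end{lemma}

\begin{proof}
Let $f(y)=\sum_{u\,(c)}K_2(m,nu^2;c)e(-2yu/c)$, so that $K_2(m,n;c)=c^{-1}\sum_yf(y)e(2y/c)$. The sum over $u$ is a Gauss sum. It vanishes unless $y\equiv nz\pmod c$ for some $z$ modulo $c'$, and
\[
f(nz)=g\,\epsilon_{c'}\sqrt{c'}\Big(\frac{n'}{c'}\Big)\sum_{\substack{x\ (c)\\ (x,c')=1}}\Big(\frac xg\Big)e\Big(\frac{x(m-nz^2)}{c}\Big).
\]
Detect $(x,c')=1$ by $\sum_{d\mid(x,c')}\mu(d)$. A term with $d>1$ has period $c'/d$ in $z$, so it is orthogonal to $e(2n'z/c')$. For $d=1$ the sum over $x$ is $c'\mathcal G((m-nz^2)/c')$ if $c'\mid m-nz^2$, and zero otherwise.
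\end{proof}

Put $y=nz$ and $k=(y^2-mn)/c'$. The sum in the lemma runs over the $y$ modulo $|n|c'$ with $n\mid y$ and $k\in n\Z$, and its terms are $\mathcal G(-k/n)e(2y/gc')$. For fixed $g\mid n$, the remaining conditions and factors in Theorem \ref{thm:main} are periodic in $c'$. Hence Theorem \ref{thm:main} follows from Theorem \ref{thm:weyl}, with $\Delta=mn$ and $h=2/g$.

Let $\cF$ be the set of integral forms
\[
F(v)=[c,y,k](v)=cv_1^2+2yv_1v_2+kv_2^2,\qquad \operatorname{disc}F:=y^2-ck=\Delta.
\]
It consists of finitely many $\Gamma$-orbits. For a real form of discriminant $\Delta$ with $c=c_F>0$, put $\alpha=\alpha_F=y/c$. Then
\begin{equation}\label{eq:square}
F(v)=c(v_1+\alpha v_2)^2-\Delta v_2^2/c,
\end{equation}
and composition with $\nn(x)$ adds $x$ to $\alpha$. Modulo $\Gamma_\infty$, there are $O(c^\eps)$ forms in $\cF$ with a given $c\ge1$. Quantities attached to a second form $F'$ carry a prime.

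If $\Delta=s^2$ is a square, the \emph{height} of $F\in\cF$ at a vector $v\in\R^2$ with $F(v)>0$ is
\[
Y(F,v)=\max_L F(v)/L(v)^2\ \ge1,
\]
where $L$ runs over the primitive integral linear factors of $F$. If $\Delta$ is not a square, we set $Y(F,v)=1$. We write $Y(F)=Y(F,e_1)$.

Suppose that $\Delta=s^2$, and let $\gamma=\left(\begin{smallmatrix}u&*\\ b&d\end{smallmatrix}\right)\in\Gamma$ with $b\ge1$. The forms vanishing at $(u,b)$ are the $[0,\iota s,k]\circ\gamma^{-1}$, with $\iota=\pm1$ and $k\in\Z$. For them
\begin{equation}\label{eq:string}
c=b^2\Big(k-\frac{2\iota sd}{b}\Big),\qquad \alpha=-\frac ub-\frac{\iota s}{c}.
\end{equation}
We call the family obtained by fixing $u/b$ and $\iota$ a \emph{string}. A form with $c>0$ lies on two strings, and $Y(F)=c/b^2$ for the one with the smaller $b$.

A pair of forms has the invariant
\begin{equation}\label{eq:j}
j=\operatorname{disc}(F-F')=cc'(\alpha-\alpha')^2-\Delta\frac{(c-c')^2}{cc'}.
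\end{equation}
The pair is called \emph{degenerate} if $j\in\{0,4\Delta\}$.

\begin{lemma}\label{lem:count}
\begin{itemize}
\item[$(i)$] The non-degenerate pairs in $\cF^2$ with invariant $j$ form $O(|j|^\eps)$ orbits under $\Gamma$, each with stabilizer $\{\pm1\}$.
\item[$(ii)$] Given $F\in\cF$, $v$ with $F(v)>0$, and $r>0$, there are $O(1+rY(F,v))$ degenerate pairs $(F,F')$ with $|F'(v)-F(v)|\le rF(v)$.
\item[$(iii)$] Let $D,Y\ge1$. There are $O((D+Y)\log 2Y)$ forms $F\in\cF$ with $c\asymp N$, $Y(F)\le Y$ and $\alpha$ in a given interval of length $D/N$.
\end{itemize}
\end{lemma}

\begin{proof}
For $(i)$, fix $F$ in its orbit. The form $F'$ is determined by $j$ and by its component orthogonal to $F$ with respect to $\operatorname{disc}$. This component lies in a fixed non-degenerate binary lattice and has discriminant $j(4\Delta-j)/4\Delta\neq0$. There are $O(|j|^\eps)$ such vectors up to automorphs of the lattice, and the stabilizer of $F$ has finite index among these. An element of $SO(\operatorname{disc})$ that fixes a non-degenerate plane pointwise is trivial.

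For $(ii)$, one of $F'\mp F$ has discriminant zero and is orthogonal to $F$. So it is zero, or an integer multiple of $L^2$ for a primitive factor $L$ of $F$. Moreover $L(v)^2\ge F(v)/Y(F,v)$.

For $(iii)$, first let $\Delta$ be a non-square. Cut the range of $(c,\alpha)$ into $O(D)$ cells on which \eqref{eq:j} gives $|j|<1$. By the proof of $(ii)$, each cell contains at most one form. Now let $\Delta$ be a square. The forms of height $\asymp Y'$ lie on strings with $b^2\asymp N/Y'$. By the spacing of the fractions $u/b$ there are $O(1+D/Y')$ relevant strings, and each contributes $O(Y')$ forms.
\end{proof}

We parametrize each branch of the conic $F=1$ by $z(\theta)$, with $\det(z,\dot z)=1$. In the coordinates $v=rz(\theta)$ we have $dv=r\,dr\,d\theta$. At a point $z$ of the conic, the \emph{tangent form} $\ell$ is the linear form defined by
\begin{equation}\label{eq:tangent}
\ell(z)=1,\qquad F(v)=\ell(v)^2-\Delta\det(z,v)^2.
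\end{equation}
The map $g_z:v\mapsto(\ell(v),\det(z,v))$ belongs to $G$.

\begin{lemma}\label{lem:conic}
Let $F,F'\in\cF$, with $j\ne0$.
\begin{itemize}
\item[$(i)$] If $F(z)=1$, the lattice $g_z\Z^2$ has a basis of vectors of length $O(Y(F,z)^{1/2})$. If $t=\det(z,v)/\ell(v)$ is small, then $Y(F,v)=Y(F,z)(1+O(|t|))$.
\item[$(ii)$] If $F(z)=F'(z)=1$, then $\ell'=\ell\pm\sqrt j\det(z,\cdot)$. There are at most four such $z$, and on each branch their parameters are $\gg j^{-1/2}$ apart.
\item[$(iii)$] If $|F'(z(\theta))-1|\le r$ with $r$ small, then $j\ge1$, and $\theta$ is within $O(r/\sqrt j)$ of the parameter of one of these points.
\end{itemize}
\end{lemma}

\begin{proof}
If $\Delta$ is not a square, then $|F|\ge1$ on $\Z^2\setminus\{0\}$, so the first minimum of $g_z\Z^2$ is $\gg1$. If $\Delta=s^2$, the primitive factors of $F$ are $L=L(z)(\ell\pm s\det(z,\cdot))$. The product of the two values $|L(z)|$ is $\asymp1$, so both are $\ll Y(F,z)^{1/2}$. At a non-zero integral vector one of the factors is a non-zero integer. Hence the first minimum is $\gg Y(F,z)^{-1/2}$, and $(i)$ follows.

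Put $\phi(\theta)=F'(z(\theta))$. In the basis $z,\dot z$ the two forms are $[1,0,-\Delta]$ and $[\phi,\dot\phi/2,*]$. So \eqref{eq:j} gives
\[
\dot\phi^2=4j\phi+4\Delta(\phi-1)^2.
\]
Thus $j\geq1$ and $|\dot\phi|\asymp\sqrt j$ as long as $\phi$ is near $1$, and $\dot\phi=\pm2\sqrt j$ where $\phi=1$. Together with B\'ezout's theorem this proves $(ii)$ and $(iii)$.
\end{proof}

\section{Smoothed sums}\label{sec:smooth}

In this section we extract the main term and prove the bound that leads to the exponent $2/3$. For $1\le T\le R$ put
\[
W=R/T,\qquad H=X/T.
\]
A \emph{weight of frequency $T$} is a real function
\[
w(c)=U\big(\sqrt c/R\big)\,\psi\big((\sqrt c-R)/W\big),
\]
extended by zero to $c\le0$, where $U$ is smooth and supported in $[1/2,2]$. If $T=1$ we take $\psi=1$. If $T>1$ we require $\psi$ to be a Schwartz function with $\widehat\psi$ supported in $1/2\le|\xi|\le2$.

By linearity we may assume that $\omega$ is the characteristic function of a residue class $\cC\subset\cF$ modulo $q$. For a function $\lambda$ of the height, let
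\[
S(w,\lambda)=\sum_{F\in\cC,\ 0\le\alpha<q}\lambda(Y(F))\,w(c)\,e(h\alpha).
\]
Fix a smooth function $\lambda_1$, equal to $1$ on $(0,1]$ and to $0$ on $[2,\infty)$, and put $\lambda_Y(t)=\lambda_1(t/Y)$.

\begin{prop}\label{prop:cusp}
There is a constant $C$, equal to zero unless $\Delta$ is a square, such that for $X^\eps\le Y\le X$ and any weight $w$ of frequency $T$,
\[
S(w,1-\lambda_Y)=C\int w+\tO\big((XY)^{1/2}T^{-1}+(X/Y)^{3/4}\big).
\]
The last term may be omitted if $Y\ge TX^\eps$.
\end{prop}

\begin{proof}
The sum is empty unless $\Delta=s^2$. In that case we sum over the strings \eqref{eq:string}, with $b\ll(X/Y)^{1/2}$ and $u$ modulo $qb$, against the weight $w_b(c)=w(c)(1-\lambda_Y(c/b^2))$. Each form is counted once, since $c/b^2$ is bounded on its other string. Replacing $\alpha$ by $-u/b$ costs $\tO(1)$.

We average over the $q$ choices of $d$ modulo $qb$, fix $\gamma$ and $k$ modulo $q$, and apply Poisson summation in $k$. The frequency $\nu$ contributes a bounded multiple of
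\[
\frac1{b^2}\,\widehat{w_b}\Big(\frac{\nu}{qb^2}\Big)\sum_{u,d\ (qb)}e\Big(-\frac{qhu+2\iota s\nu d}{qb}\Big).
\]
Here $u$ and $d$ have prescribed residues modulo $q$, and $ud\equiv1+bu'\pmod{qb}$ for a prescribed $u'$. Remove the part of $q$ prime to $b$ by the Chinese remainder theorem, and detect the residue of $u$ by additive characters. This leaves $O(1)$ Kloosterman sums, which are $\ll b^{1/2+\eps}$ by Weil's bound, because $h\ne0$. We have $\widehat{w_b}(\xi)\ll_B H(1+H|\xi|)^{-B}$ for all $B$. So the terms $\nu\ne0$ contribute $\tO((X/Y)^{3/4})$, and $O(1)$ if $Y\ge TX^\eps$.

The terms $\nu=0$ give $\sum_br(b)b^{-2}\int w_b$, where
\[
r(b)=\sum_{u\ (qb),\ (u,b)=1}f_b(u)e(-hu/b).
\]
The function $f_b$ is bounded and has period $q$: as $d$ varies, $\gamma$ runs over all elements of $SL_2(\Z/q\Z)$ with the given first column. Detect $(u,b)=1$ by $\sum_{t\mid(u,b)}\mu(t)$. Only the $t$ with $(b/t)\mid qh$ survive, so $r(b)\ll1$. Finally $w_b=w$ unless $b\gg(X/Y)^{1/2}$. The proposition follows, with $C=\sum r(b)b^{-2}$.
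\end{proof}

Let $\Gamma'=\pm\Gamma(q)$ and $\Gamma'_\infty=\nn(q\Z)$. Let $\mathrm{Kl}(c)$ be the sum of $e(-h(\gamma_{11}+\gamma_{22})/c)$ over the $\gamma\in\Gamma'_\infty\backslash\Gamma'/\Gamma'_\infty$ with $\gamma_{21}=c$; thus $\mathrm{Kl}(-c)=\mathrm{Kl}(c)$. By Goldfeld and Sarnak \cite[Theorem 1]{GS}, the series $\sum_{c>0}\mathrm{Kl}(c)c^{-2z}$ is meromorphic and of polynomial growth in $\Re z\geq1/2+\eps$. Its poles $z$ are such that $z(1-z)$ is an exceptional eigenvalue of $\Gamma'$, so $z\le1/2+7/64$ by Kim and Sarnak \cite{KS}. By Mellin inversion,
\begin{equation}\label{eq:kl}
\sum_{c\ne0}\frac{\mathrm{Kl}(c)}{|c|}J(c)\lap X^{7/32}
\end{equation}
whenever $J$ is supported in $|c|\ll X$ and $c^iJ^{(i)}(c)\ll_i1$ for $|c|\ge1/2$.

\begin{prop}\label{prop:L2}
If $w$ has frequency $T$ and $Y=TX^\eps$, then $S(w,\lambda_Y)\lap(XT)^{1/2}+X^{39/64}$.
\end{prop}

\begin{proof}
Let $F_*=[1,0,-\Delta]$, and let $\mathsf t(\theta)$ be the one-parameter group that preserves $F_*$ and satisfies $z(\theta)=\mathsf t(\theta)e_1$. Fix a small $\theta_0>0$. Call $\phi$ \emph{admissible} if it is a sum of $O(1)$ functions
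\[
\Omega(v/R)\,\psi\big((\sqrt{F_*(v)}-R)/W\big),
\]
with $\psi$ as in the definition of a weight, and $\Omega$ smooth and supported in $\{rz(\theta):1/2\le r\le2,\ |\theta|\le\theta_0\}$. With $\alpha_0(g)=g_{12}/g_{11}$, define a function on $G/\Gamma'$ by
\[
\cP_\phi(g)=\sum_{\gamma\in\Gamma'/\Gamma'_\infty}\phi(g\gamma e_1)\,e(h\alpha_0(g\gamma)).
\]

The class $\cC$ is a finite union of orbits $F_0\circ\Gamma'$. Modulo the stabilizer of $F_0$, the part of the conic $F_0=1$ of height at most $2Y$ has parameter length $O(\log X)$. We apply a smooth partition of unity to it, and note that $\alpha_{F_*\circ g}=\alpha_0(g)+O(1/X)$ when $\phi(ge_1)\neq0$. It follows that $S(w,\lambda_Y)$ is, up to $\tO(1)$, a sum of $O(\log X)$ values $\cP_\phi(g_z)$. Here $\phi$ is admissible, $F_0=F_*\circ g_z$ and $Y(F_0,z)\ll Y$.

We first bound the $L^2$-norm. Unfolding gives
\[
\|\cP_\phi\|_2^2\ll H+X\Big|\sum_{c\ne0}\frac{\mathrm{Kl}(c)}{|c|}J(c)\Big|,
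\]
where, with $\delta_0$ the Dirac mass,
\[
J(c)=\frac1X\iint\phi(v)\overline{\phi(v')}\,e\Big(\frac hc\Big(\frac{v_1'}{v_1}+\frac{v_1}{v_1'}\Big)\Big)\delta_0(\det(v,v')-c)\,dv\,dv'.
\]
Write $v=rz(\theta)$ and $v'=r'z(\theta')$. Since $\theta_0$ is small, the equation $\det(v,v')=c$ defines $\theta'-\theta$ as a smooth function of $c/rr'$. So $J(c)$ is a sum of integrals of $\psi_1((r-R)/W)\overline{\psi_2}((r'-R)/W)$ against smooth functions of $(r/R,r'/R)$. For $T>1$ the $\widehat{\psi_i}$ vanish near $0$. Hence $c^iJ^{(i)}(c)\ll_iT^{-2}$ for $|c|\ge1/2$, and \eqref{eq:kl} yields
\begin{equation}\label{eq:norm}
\|\cP_\phi\|_2^2\lap H+X^{39/32}T^{-2}.
\end{equation}

Complete the generator $D_0$ of $\mathsf t$ to a basis $D_0,D_1,D_2$ of the Lie algebra, acting on the left. We have $D\alpha_0=D_{12}/g_{11}^2$ for any $D$. So $D_0$, $T^{-1}D_1$ and $T^{-1}D_2$ send $\cP_\phi$ to series of the same kind. Apply the Sobolev inequality once in each coordinate of the box
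\[
\{\mathsf t(\theta)\exp(x_1D_1+x_2D_2)g_z:\ |\theta|\le\theta_0,\ |x_i|\le\theta_0/T\}.
\]
This gives $|\cP_\phi(g_z)|^2\ll\mu T^2\max\|\cP_{\phi'}\|_2^2$, with $\phi'$ admissible and $\mu$ the multiplicity of the box in $G/\Gamma'$.

If $g$ and $g\gamma$ both lie in the box, then $g_z\gamma g_z^{-1}$ is bounded and moves $F_*$ by $O(1/T)$. In the basis given by Lemma \ref{lem:conic}$(i)$, the integral form $F_0\circ\gamma-F_0$ therefore has coefficients $O(Y/T)$. Each such form comes from $O(1)$ of these $\gamma$. Thus $\mu\lap1$, and \eqref{eq:norm} completes the proof.
\end{proof}

\section{Additive energy under projective maps}\label{sec:energy}

Let $\cS$ be a finite multiset of points $p=(\xi,\beta)\in\R^2$. We denote by $\En(\cS;D,L)$ the number of quadruples in $\cS^4$ with
\[
|\xi_1+\xi_2-\xi_3-\xi_4|\le1/D,\qquad|\beta_1+\beta_2-\beta_3-\beta_4|\le1/L,
\]
and we put $\En(\cS)=\En(\cS;\delta,\delta^3)$. The usual argument with the Fej\'er kernel shows that
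\begin{equation}\label{eq:fejer}
\iint_{\cR}\Big|\sum_{p\in\cS}a_pe(\theta\xi+l\beta)\Big|^4d\theta\,dl\ll DL\,\En(\cS;D,L)
\end{equation}
for $|a_p|\le1$ and any $D\times L$ rectangle $\cR$ with sides parallel to the axes. The reverse inequality holds if $a_p=1$ and $\cR$ is centered at the origin. Consequently
\begin{equation}\label{eq:mono}
\En(\cS;D',L')\ll\frac{DL}{D'L'}\En(\cS;D,L)\quad(D'\le D,\ L'\le L),\qquad
\En\Big(\bigcup_{i\le M}\cS_i\Big)\ll M^3\sum_{i\le M}\En(\cS_i).
\end{equation}
In particular, moving the points by $(O(\delta^{-1}),O(\delta^{-3}))$ changes $\En(\cS)$ by a bounded factor.

For a constant $B\ge1$ let $\cR_B=[-B,B]\times[1/B,B]$. The maps
\[
\pi_\sigma(\xi,\beta)=\frac{(\xi,\beta)}{1+\sigma\xi}
\]
satisfy $\pi_{\sigma+t}=\pi_t\pi_\sigma$.

\begin{thm}\label{thm:energy}
If $\cS\subset\cR_B$ is $\delta^{-1}$-separated, then
\[
\int_{|\sigma|\le1/4B}\En(\pi_\sigma\cS)\,d\sigma\ll_{B,\eps}\delta^{2+\eps}|\cS|.
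\]
\end{thm}

When $|\cS|\asymp\delta^2$, this is the size of the diagonal contribution. Decoupling will reduce the theorem to the following local statement, which is proved at the end of the section.

\begin{lemma}\label{lem:cap}
Fix $p_1\in\cS$. For $p_2,p_3,p_4\in\cS$ at distance $O(\delta^{-1/2})$ from $p_1$, consider the set of $|\sigma|\le1/3B$ for which $(p_1,\dots,p_4)$ is counted in $\En(\pi_\sigma\cS)$. The sum of the measures of these sets is $O(\delta\log\delta)$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:energy}]
We use the theorem of Bourgain and Demeter \cite[Theorem 1.1]{BD} for the surface $(\xi,\beta,\xi\beta)$ and the exponent $4$, in its local form. Let $\mathfrak b\subset\R^3$ be a ball of radius $D\ge1$ and center $x_0$, and let $\tau$ run over a grid of squares of side $D^{-1/2}$. For points $p$ in a bounded set, it states that
\begin{multline}\label{eq:dec}
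\int_{\mathfrak b}\Big|\sum_pa_pe\big(x\cdot(\xi,\beta,\xi\beta)\big)\Big|^4dx\\
\ll D^{1+\eps}\sum_\tau\int_{\R^3}\Big|\sum_{p\in\tau}a_pe\big(x\cdot(\xi,\beta,\xi\beta)\big)\Big|^4\Big(1+\frac{|x-x_0|}{D}\Big)^{-30}dx.
\end{multline}

Let $f_\sigma(\theta,l)=\sum_{p\in\pi_\sigma\cS}e(\theta\xi+l\beta)$. We must show that the integral of $|f_\sigma|^4$ over $|\sigma|\le1/4B$, $|\theta|\le\delta$, $|l|\le\delta^3$ is $\lap\delta^6|\cS|$. Three points of a quadruple leave $O(1)$ choices for the fourth. So by \eqref{eq:fejer} the range $|l|\le\delta$ contributes $\ll\delta^2|\cS|^3\ll\delta^6|\cS|$.

Consider now $L\le|l|\le2L$, where $\delta\le L\le\delta^3$, and put $D=\min(\delta,L/\delta)$. We replace $\sigma$ by $\sigma+t$ and average over $|t|\le D/L$, enlarging the range of $\sigma$ to $|\sigma|\le1/3B$. In terms of $(\xi,\beta)\in\pi_\sigma\cS$, the phase of $f_{\sigma+t}$ is
\[
\frac{\theta\xi+l\beta}{1+t\xi}=\theta\xi+l\beta-lt\,\xi\beta+\frac{(lt^2\beta-\theta t)\xi^2}{1+t\xi}.
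\]
Since $|\theta t|\le1$ and $|lt^2|\le2$, the last term has bounded derivatives in $(\xi,\beta)$. We expand its exponential in a Fourier series in $(\xi,\beta)$, whose coefficients decay rapidly and uniformly in $\theta,l,t$. This removes the term at the price of coefficients $|a_p|\le1$ independent of $\theta,l,t$. Next we take $u=-lt$ as a new variable, and cover the region $|\theta|\le\delta$, $|l|\le2L$, $|u|\le2D$ by balls of radius $D$. We apply \eqref{eq:dec} to each ball, and then \eqref{eq:fejer} for each fixed $u$. The range considered thus contributes
\[
\ll D^{1+\eps}\delta L\int_{|\sigma|\le1/3B}\sum_\tau\En(\pi_\sigma\cS\cap\tau;\delta,L)\,d\sigma.
\]
If $L\le\delta^2$, then $D=L/\delta$ and the sum over $\tau$ is trivially $\ll|\cS|(\delta^2/D)^2$. If $L>\delta^2$, then $D=\delta$, and the integral is $\lap(\delta^3/L)\,\delta|\cS|$ by \eqref{eq:mono} and Lemma \ref{lem:cap}. In both cases the contribution is $\lap\delta^6|\cS|$.
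\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cap}]
Put $r=\delta^{-1/2}$ and $p_i-p_1=(x_i,y_i)$. By symmetry we assume $|x_3|\le|x_4|$. At distance $O(r)$ from $p_1$, the map $\pi_\sigma$ is affine up to $O(1/\delta)$. So only $p_2=p_3+p_4-p_1+O(1/\delta)$ can contribute, and there are $O(1)$ such points for given $p_3,p_4$.

Let $(\iota_1,\dots,\iota_4)=(1,1,-1,-1)$ and $t=\sigma/(1+\sigma\xi_1)$. The condition on the second coordinates implies $g(t)\ll\delta^{-3}$, where
\[
g(t)=\sum_i\frac{\iota_i\beta_i}{1+tx_i}=\sum_{k\ge0}m_k(-t)^k,\qquad m_k=\sum_i\iota_i\beta_ix_i^k.
\]
Let $\mu=\max(|m_0|,|m_1|,|m_2|)$. The sequence $m_0-\beta_1,m_1,m_2,\dots$ satisfies the linear recurrence with characteristic roots $x_2,x_3,x_4$. Hence $|m_k|\le(O(r))^{k-2}(\mu+|x_3x_4|)$ for $k\ge3$. It follows that
\[
g(t)=m_0-m_1t+m_2t^2+O(r\mu+r|x_3x_4|)
\]
in the $C^2$-norm. If $\mu$ exceeds a large multiple of $r|x_3x_4|$, then at each $t$ one of $|g|,|g'|,|g''|$ is $\gg\mu$. Since $g$ is a rational function of bounded degree, the set where $g\ll\delta^{-3}$ then has measure $O((\delta^3\mu)^{-1/2})$.

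To bound $\mu$ from below, put $M_k=\beta_3x_3^k+\beta_4x_4^k-\beta_1x_1^k$, so that $M_k+m_k=\beta_2x_2^k$. Then $(M_0+m_0)(M_2+m_2)=(M_1+m_1)^2$, and so $\mu\gg|M_0M_2-M_1^2|$. A direct computation gives
\[
M_0M_2-M_1^2=\beta_4x_4z+\beta_3y_4x_3^2,\qquad z=y_3x_4-2\beta_3x_3.
\]
The last term is $O(r|x_3x_4|)$. Thus, for a large constant $C_1$,
\begin{equation}\label{eq:sublevel}
|z|>C_1r|x_3|\quad\Longrightarrow\quad\text{the measure is }O\big((\delta^3|x_4z|)^{-1/2}\big).
\end{equation}
In the summation we use that a vertical strip of width $1/\delta$ contains $O(\delta^{1/2})$ of the points under consideration. Let $C_2$ and $C_3$ be large constants.

If $|x_3|\ge C_2/\delta$, then $|z|\asymp|x_3|$. These terms contribute
\[
\ll\delta^{-3/2}\Big(\delta^{1/2}\sum_{1\le i\ll\delta^{1/2}}(\delta/i)^{1/2}\Big)^2\ll\delta.
\]

There remain $O(\delta^{1/2})$ points $p_3$ with $|x_3|<C_2/\delta$. Among them $O(1)$ have $|y_3|\le1/\delta$, and these contribute $O(\delta)$ trivially. For each of the others write $z=y_3(x_4-x^*)$, with $x^*=2\beta_3x_3/y_3$. There are $O(\delta^{1/2})$ points $p_4$ with $\min(|x_4|,|x_4-x^*|)\le C_3/\delta$, and we count them trivially. For the remaining $p_4$ the hypothesis of \eqref{eq:sublevel} holds, because $|x_3|\asymp|y_3x^*|$ and $|x^*|\le|x_4-x^*|+O(r)$. They contribute
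\[
\ll(\delta^3|y_3|)^{-1/2}\sum_{p_4}|x_4(x_4-x^*)|^{-1/2}\ll|y_3|^{-1/2}\log\delta\le\delta^{1/2}\log\delta.
\]
Summation over $p_3$ proves the lemma.
\end{proof}

\section{A bilinear form in the roots}\label{sec:bil}

Let $N,A,T>0$, and put $P=NA$ and $\kappa=\delta^8/(TP)$. In this section we assume that
\begin{equation}\label{eq:range}
Z\le T\le\delta^4,\qquad P\ge Z,\qquad\kappa\gg1,\qquad\delta^{5/2}\ll N\le X.
\end{equation}
For a form with $c>0$ put $\beta=(N/c)^{1/2}$. Let $a_F$ and $a'_F$ be coefficients on $\cF$, bounded by $1$, invariant under $\Gamma'_\infty$ and supported on $c\asymp N$. Let $\Upsilon$ be smooth and supported on $|\zeta|\asymp1$. We consider
\[
\cB=\sum_{(F,F')\in\cF^2/\Gamma'_\infty}a_Fa'_{F'}\,\Upsilon(\zeta)\,e\Big(T\,\frac{\beta\pm\beta'}{\zeta}\Big),\qquad\zeta=\frac{\alpha-\alpha'}{A}.
\]
This sum has about $NP$ terms.

\begin{prop}\label{prop:bil}
\begin{itemize}
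\item[$(i)$] If both sequences are supported on $Y(F)\le2\delta$, then $\cB\lap NZ(1+A)^{1/4}$.
\item[$(ii)$] If both sequences are supported on $Y(F)\asymp Y$, where $\delta\le Y\le\delta^{3/2}$, then $\cB\lap\kappa NZ(1+\delta^3/N)^{1/2}$.
\end{itemize}
\end{prop}

Part $(ii)$ is needed only when $\Delta$ is a square. For part $(i)$ we first transfer Theorem \ref{thm:energy} to the roots, sorting them by their local density.

Let $M(F)$ be the number of $F'\in\cF$ with $c'>0$, $|\alpha-\alpha'|\le\delta/N$ and $|\beta-\beta'|\le1/\delta$. Let $\cF_M$ be the set of forms with $c\asymp N$, $Y(F)\le2\delta$ and $M\le M(F)<2M$. Put $\eta=\delta^2/N$, and cut $[0,q)$ into intervals $I$ of length $\eta$, the last one possibly shorter. With $x_I$ the left end of $I$, define the multiset
\[
\cS_I=\big\{\big((\alpha-x_I)/\eta,\ \beta\big):F\in\cF_M,\ \alpha\in I\big\}.
\]

\begin{lemma}\label{lem:roots}
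We have $\sum_I|\cS_I|\lap N/M$. For all sufficiently small $\rho>0$,
\[
\int_{|\sigma|\le\rho}\sum_I\En(\pi_\sigma\cS_I)\,d\sigma\lap M^2\delta^4(1+\rho/\eta).
\]
\end{lemma}

\begin{proof}
For $g\in G$ and $F\in\cF$ with $F(ge_1)>0$, put
\[
p_g(F)=\big(\alpha_{F\circ g},\ \delta\,c_{F\circ g}^{-1/2}\big).
\]
The points of $\cS_I$ are of this form, with $g=g_I=\nn(-x_I)\da(\eta)$. Right multiplication of $g$ by $\nn(x)$ or $\da(y)$ translates or rescales the two coordinates. By \eqref{eq:square},
\begin{equation}\label{eq:twist}
p_{g\nb(\sigma)}(F)=\pi_\sigma p_g(F)+O(\delta^{-4})\qquad(p_g(F)\in\cR_B,\ |\sigma|\le1/3B).
\end{equation}
Let $M_g(F,t)$ be the number of $F'\in\cF$ with $\|p_g(F')-p_g(F)\|_\infty\le t/\delta$. Let $\cF_B(g)$ be the set of $F\in\cF$ with
\[
p_g(F)\in\cR_B,\qquad Y(F,ge_1)\le B\delta,\qquad M_g(F,1/B)\le2M,\qquad M_g(F,B)\ge M.
\]
Put $\Theta_B(g)=\En(p_g(\cF_B(g)))$. Both $|\cF_B(g)|$ and $\Theta_B(g)$ are functions on $\Gamma\backslash G$. Let
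\[
\cO_\rho=\{\nb(\sigma)\nn(x)\da(y):|\sigma|\le\rho,\ |x|\le1,\ 1\le y\le2\}.
\]
Right multiplication by $g'\in\cO_{1/4B}$ changes the relevant heights, and the distances of order $1/\delta$, by bounded factors. So there is $B'\geq B$, depending only on $B$, with
\begin{equation}\label{eq:stable}
\cF_B(g)\subset\cF_{B'}(gg')\qquad(g'\in\cO_{1/4B}).
\end{equation}

We claim that for every $B$,
\begin{equation}\label{eq:haar}
\int_{\Gamma\backslash G}|\cF_B(g)|\,dg\lap\frac{\delta^2}{M},\qquad\int_{\Gamma\backslash G}\Theta_B(g)\,dg\lap M^2\delta^4.
\end{equation}
The number $M|\cF_B(g)|$ is at most the number of pairs $(F,F')$ with $p_g(F)\in\cR_B$, $Y(F,ge_1)\le B\delta$ and $\|p_g(F')-p_g(F)\|_\infty\le B/\delta$. We unfold the integral of this count, with $dg=r\,dr\,d\theta\,dx$. Here $r\asymp\delta$, and $x$ lies in an interval of bounded length.

By Lemma \ref{lem:count}$(ii)$, each $F$ belongs to $O(1)$ degenerate pairs. Modulo the stabilizer of $F$, the variable $\theta$ runs over a set of measure $O(\log\delta)$. So the degenerate pairs contribute $\tO(\delta^2)$. The other pairs have $1\le j\ll\delta^2$ by \eqref{eq:j}. By Lemma \ref{lem:conic}$(iii)$, each of their orbits contributes $O(\delta/\sqrt j)$. By Lemma \ref{lem:count}$(i)$ the total is again $\tO(\delta^2)$. This proves the first estimate.

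For the second, the invariance of the Haar measure, \eqref{eq:stable} and \eqref{eq:twist} give
\[
\int\Theta_B(g)\,dg\ll\iint_{|\sigma|\le1/4B'}\Theta_B(g\nb(\sigma))\,d\sigma\,dg\ll\iint_{|\sigma|\le1/4B'}\En\big(\pi_\sigma p_g(\cF_{B'}(g))\big)\,d\sigma\,dg.
\]
The multiset $p_g(\cF_{B'}(g))$ is a union of $O(M)$ sets that are $\delta^{-1}$-separated. By \eqref{eq:mono} and Theorem \ref{thm:energy}, the inner integral is $\lap M^3\delta^2|\cF_{B'}(g)|$. This proves \eqref{eq:haar}.

Next, the sets $g_I\cO_\rho$ together cover each point $\Gamma g$ at most $O(1+\rho/\eta)$ times. Indeed, the bottom rows of their elements lie in a centered rectangle of area $O(\rho/\eta)$. The bottom rows of $\Gamma g$ are the primitive vectors of a unimodular lattice, so $O(1+\rho/\eta)$ of them lie in this rectangle. The bottom row determines an element $g^*\in\Gamma g$ up to $\Gamma_\infty$. The condition $g^*_{12}/g^*_{22}=-x_I+O(\eta)$ then leaves $O(1)$ choices for $g^*$ and $I$.

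Finally, $\cS_I\subset p_{g_I}(\cF_B(g_I))$ for a suitable $B$. By \eqref{eq:twist} and \eqref{eq:stable}, for $g'=\nb(\sigma)\nn(x)\da(y)\in\cO_{1/4B}$ we have
\[
|\cS_I|\le|\cF_{B'}(g_Ig')|,\qquad\En(\pi_\sigma\cS_I)\ll\Theta_{B'}(g_Ig').
\]
We integrate the first inequality over $\cO_{1/4B}$ and the second over $\cO_\rho$, sum over $I$, and apply \eqref{eq:haar}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bil}$(i)$]
By a dyadic decomposition and by symmetry, we may assume that $F\in\cF_M$ and $F'\in\cF_{M'}$ with $M\le M'$. Put
\[
\rho=\eta/A=\delta^2/P,\qquad\rho'=(T\rho)^{-1/2}.
\]
From \eqref{eq:range} we get
\begin{equation}\label{eq:sizes}
\rho^2\le\delta^{-3},\qquad\rho\ll\rho',\qquad T\rho\gg\delta,\qquad T\rho'=\delta^3\kappa^{-1/2},\qquad P/T\ll\delta.
\end{equation}

Let $\alpha\in I$. Write $x=(\alpha-x_I)/A\in[0,\rho]$ and $u=A/(x_I-\alpha')$, so that $|u|\asymp1$ and $1/\zeta=u/(1+ux)$. We cut the range of $u$ by a grid of mesh $\rho'$, and write $u=u_0+t$ with $u_0$ in the grid and $0\le t<\rho'$. Then
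\begin{align*}
\frac{\beta u}{1+ux}&=\frac{\beta u_0}{1+u_0x}+\frac{t\beta}{(1+u_0x)^2}-\frac{\beta t^2x}{(1+ux)(1+u_0x)^2},\\
\frac{\beta'u}{1+ux}&=\beta'u-\frac{\beta'u^2x}{1+u_0x}+\frac{\beta'u^2tx^2}{(1+ux)(1+u_0x)}.
\end{align*}
In each line the first term depends on only one of the forms. The last term, multiplied by $T$, is a function of $(x/\rho,t/\rho',\beta,\beta')$ with bounded derivatives, since $T\rho\rho'^2=1$ and $T\rho^2\rho'\ll1$. The same holds for $\Upsilon(\zeta)$. We separate the variables in these factors by Fourier series.

The part of $\cB$ belonging to $(I,u_0)$ is therefore $\ll\sum_{F'}|f(F')|$, where, for some $|b_F|\le1$,
\[
f(F')=\sum_{F\in\cF_M,\ \alpha\in I}b_F\,e\big(\mp T\rho\beta'u^2\,\tilde\xi+Tt\,\tilde\beta\big),\qquad
\tilde\xi=\frac{x/\rho}{1+u_0x},\quad\tilde\beta=\frac{\beta}{(1+u_0x)^2}.
\]
The points $(\tilde\xi,\tilde\beta)$ differ from those of $\pi_{2u_0\rho}\cS_I$ by $(O(\rho),O(\rho^2))$. The points $(T\rho\beta'u^2,Tt)$ lie in a rectangle with sides $O(T\rho)$ and $T\rho'$. If two of them lie in the same unit square, their values of $\alpha'$ differ by $O(A/T)=O(\delta/N)$ and their values of $\beta'$ by $O(1/\delta)$. So each unit square contains $O(M')$ of them.

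The frequencies of $f$ are bounded, so we may compare the sum over $F'$ with an integral. By \eqref{eq:fejer}, \eqref{eq:mono} and \eqref{eq:sizes},
\[
\sum_{F'}|f(F')|^4\ll M'\,T^2\rho\rho'\,\kappa^{1/2}\,\En(\pi_{2u_0\rho}\cS_I).
\]
By Lemma \ref{lem:roots}, the number of pairs $(I,F')$ that occur is $\lap N/(M'\rho)$. We apply H\"older's inequality to the sum over these pairs, and average the result over the translates of the grid. Using Lemma \ref{lem:roots} again, we find
\begin{align*}
|\cB|^4&\lap\Big(\frac{N}{M'\rho}\Big)^3M'T^2\rho\,\kappa^{1/2}\int_{|u_0|\ll1}\sum_I\En(\pi_{2u_0\rho}\cS_I)\,du_0\\
&\lap\frac{M^2}{M'^2}\,N^3T^2\rho^{-3}\kappa^{1/2}\delta^4\Big(1+\frac1A\Big)\le N^4\delta^{14}\kappa^{-3/2}(1+A).
\end{align*}
Since $\delta^{14}=Z^4$, this proves $(i)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bil}$(ii)$]
The forms lie on strings $\Lambda$ with $b^2\asymp N/Y$. The points $\alpha_\Lambda=-u/b$ are $\gg Y/N$ apart. So there are $O(N/Y)$ strings and $O(NP/Y^2)$ relevant pairs of strings, modulo $\Gamma'_\infty$.

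Put $\zeta_0=(\alpha_\Lambda-\alpha_{\Lambda'})/A$. By \eqref{eq:string}, $\zeta=\zeta_0-s(\iota\beta^2-\iota'\beta'^2)/P$. We have $T/P\le\kappa$. Hence replacing $\zeta$ by $\zeta_0$ in the phase leaves a factor whose derivatives of order $i$ in $(\zeta_0,\beta,\beta')$ are $O(\kappa^i)$. After a smooth truncation, its Fourier transform has $L^1$-norm $O(\kappa^{3/2})$, by Cauchy's inequality and Plancherel's formula. Therefore
\begin{equation}\label{eq:strings}
\cB\ll\kappa^{3/2}\sum_{\Lambda,\Lambda'}|f_\Lambda(T/\zeta_0)|\,|f'_{\Lambda'}(\pm T/\zeta_0)|,
\end{equation}
where $f_\Lambda(l)=\sum_{F\in\Lambda,\,c\asymp N}b_Fe(l\beta)$ for some $|b_F|\le1$, and similarly for $f'_{\Lambda'}$.

For fixed $\Lambda$, the values $T/\zeta_0$ are $O(T)$, each occurs at most twice, and they are $\gg TY/P\gg1$ apart. As in \eqref{eq:fejer}, it follows that $\sum_{\Lambda,\Lambda'}|f_\Lambda(T/\zeta_0)|^4\ll T\mathcal N$. Here $\mathcal N$ counts the strings modulo $\Gamma'_\infty$, together with integers $k_1,\dots,k_4\asymp Y$, such that
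\[
g(\vartheta):=t_1+t_2-t_3-t_4\ll Y^{-1/2}T^{-1},\qquad t_i=(k_i+\vartheta)^{-1/2},
\]
and $\vartheta\in[0,1)$ is the fractional part of $-2\iota sd/b$.

If $k_3\in\{k_1,k_2\}$, then $k_4$ is determined, and these terms give $O(NY)$. Otherwise there are $O(1)$ possible $k_4$ for given $k_1,k_2,k_3$. At a solution,
\[
-2g'(\vartheta)=t_1^3+t_2^3-t_3^3-t_4^3=-3(t_1+t_2)(t_1-t_3)(t_2-t_3)+O(Y^{-3/2}T^{-1}).
\]
Since $Y^2=o(T)$, this gives $|g'|\asymp Y^{-7/2}|k_1-k_3||k_2-k_3|$. As $g$ is algebraic of bounded degree, $\vartheta$ lies in $O(1)$ intervals of length $O(Y^3/(T|k_1-k_3||k_2-k_3|))$. An interval of length $t$ contains $O(1+tN/Y)$ of the $\vartheta$, by the spacing of the fractions $d/b$. Hence
\[
\mathcal N\lap NY+Y^3+NY^3/T\ll NY+Y^3.
\]
The same holds for $f'$. H\"older's inequality in \eqref{eq:strings} now gives
\[
\cB\lap\kappa^{3/2}\Big(\frac{NP}{Y^2}\Big)^{1/2}\big(T(NY+Y^3)\big)^{1/2}=\kappa^{3/2}N\Big(\frac{TP}{Y}\Big)^{1/2}\Big(1+\frac{Y^2}{N}\Big)^{1/2}.
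\]
It remains to note that $TP/Y\le Z^2/\kappa$.
\end{proof}

\section{Short sums and the asymptotic formula}\label{sec:asymp}

We can now treat the frequencies near $X^{1/3}$.

\begin{prop}\label{prop:short}
Let $w$ be a weight of frequency $T\in[Z,\delta^4]$, with $U=1$ near $1$. Let $\lambda=\lambda_\delta$, or $\lambda=\lambda_{2Y}-\lambda_Y$ with $\delta\le Y\le\delta^{3/2}$. Then
\[
S(w,\lambda)\lap(XZ)^{1/2}=X^{15/23}.
\]
\end{prop}

\begin{proof}
Put $Q=H/Z=\delta^8/T$. Then $T\le Q\le\delta Z$, $H=TW^2$ and $\delta^{7/2}\le W^2\le Q$.

\emph{Step 1: the pair correlation.} Fix an even function $K\in C_c^\infty(\R)$ with $\widehat K\ge0$ and $\widehat K(0)>0$. For $d\ge1$ let
\[
V_d=\sum_{\substack{(F,F')\in\cF^2/\Gamma_\infty\\ F\equiv F'\ (q)}}\lambda(Y(F))\lambda(Y(F'))\,w(d^2c)w(d^2c')\,K\Big(\frac{TZ(\alpha-\alpha')}{d^2}\Big).
\]
By Poisson summation,
\[
V_d=\frac{d^2}{q^2TZ}\sum_{\cC'}\sum_{h'\in q^{-1}\Z}\widehat K\Big(\frac{d^2h'}{TZ}\Big)\Big|\sum_{F\in\cC',\ 0\le\alpha<q}\lambda(Y(F))w(d^2c)e(h'\alpha)\Big|^2,
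\]
where $\cC'$ runs over all residue classes modulo $q$. Every term is non-negative, so $|S(w,\lambda)|^2\ll TZ\sum_dV_d$. It suffices to prove that
\begin{equation}\label{eq:goal}
V:=\sum_{d\ge1}V_d\lap H.
\end{equation}
The terms $d>1$ have been added in order to obtain a sum over a full lattice.

Up to a negligible error, $d^2c$ and $d^2c'$ are $X+\tO(H)$. All heights are $O(\delta^{3/2})$, hence less than $T$. By Lemma \ref{lem:count}$(ii)$, the degenerate pairs contribute $\tO(H)$.

Now fix a representative $(F,F')$ of a non-degenerate $\Gamma$-orbit; the condition $F\equiv F'$ depends only on the orbit. The pairs $(F\circ\gamma,F'\circ\gamma)$ modulo $\Gamma_\infty$, together with $d$, correspond to the non-zero vectors $v=d\gamma e_1\in\Z^2$, up to sign. By \eqref{eq:j}, the orbit contributes $\frac12\sum_{v\in\Z^2}f(v)$ to $V$, where
\begin{gather*}
f(v)=\lambda(Y(F,v))\lambda(Y(F',v))\,w(F(v))w(F'(v))\,K(TZ\varrho(v)),\\
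\varrho^2=\frac1{FF'}\Big(j+\Delta\frac{(F-F')^2}{FF'}\Big).
\end{gather*}

\emph{Step 2: linearization.} For a point $z$ with $F(z)=F'(z)=1$, let $\ell,\ell'$ be the tangent forms, and put
\[
x=(\ell(v)-R)/W,\qquad x'=(\ell'(v)-R)/W.
\]
By Lemma \ref{lem:conic}, $f(v)$ is negligible unless $1\le j\ll Q^2$ and $x,x'=\tO(1)$ for one such $z$. These parallelograms are disjoint, and $\det(z,v)=\tO(W/\sqrt j)$ on each of them. Only the $z$ with $Y(F,z)\ll\delta^{3/2}\le W^2$ matter. For these, the parallelogram contains $\tO(W^2)$ lattice points, by Lemma \ref{lem:conic}$(i)$.

On the parallelogram, \eqref{eq:tangent} and Lemma \ref{lem:conic}$(i)$ give
\[
\frac{\sqrt{F(v)}-R}{W}=x+\tO\Big(\frac1{Tj}\Big),\qquad\lambda(Y(F,v))=\lambda(Y(F,z))+\tO\Big(\frac1{T\sqrt j}\Big),
\]
and likewise for $F'$. Moreover
\[
K(TZ\varrho(v))=K\Big(\frac{\sqrt j}{Q}\Big)-\frac{x+x'}{T}\cdot\frac{\sqrt j}{Q}K'\Big(\frac{\sqrt j}{Q}\Big)+\tO(T^{-2}).
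\]
By Lemma \ref{lem:count}$(i)$, all these errors contribute $\lap W^2(Q/T+Q^2/T^2)\ll H$. The orbits with $j\ll T$ contribute $\lap TW^2=H$ in total.

We insert a smooth dyadic partition of unity in $j$. Then \eqref{eq:goal} is reduced to the bound $V(P)\lap H$, for $T^{1/2}\le P\ll Q$, where
\[
V(P)=\sum_{\substack{(F,F')\in\cF^2/\Gamma\\ F\equiv F'\ (q)}}K_1\Big(\frac{\sqrt j}{P}\Big)\sum_z\lambda(Y(F,z))\lambda(Y(F',z))\sum_{v\in\Z^2}\psi_1(x)\psi_2(x').
\]
Here $K_1$ is smooth and supported in $[1/2,2]$. Each $\psi_i$ is $\psi(x)$ or $x\psi(x)$, so $\widehat{\psi_i}$ is supported in $1/2\le|\xi|\le2$.

\emph{Step 3: Poisson summation.} We have $|\det(\ell,\ell')|=\sqrt j$. So the sum over $v$ equals
\[
\frac{W^2}{\sqrt j}\sum_{\mu,\mu'}\widehat{\psi_1}(W\mu)\,\widehat{\psi_2}(W\mu')\,e(-R(\mu+\mu')),
\]
taken over the real $\mu,\mu'$ for which the linear form $\mu\ell+\mu'\ell'$ is integral. The zero form does not contribute. Any other one is $\Gamma$-equivalent to $\nu v_2$ for a unique $\nu\ge1$, and the stabilizer of $\nu v_2$ is $\Gamma_\infty$. Hence $V(P)=2\sum_{\nu\ge1}V(P,\nu)$, where $V(P,\nu)$ is the same expression summed over $\cF^2/\Gamma_\infty$, with the single frequency $\mu\ell+\mu'\ell'=\nu v_2$.

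Put $N=(P/\nu W)^2$ and $A=P/N$, and define $\beta,\beta',\zeta$ as in Section \ref{sec:bil}. Writing $\ell=\ell_1v_1+\ell_2v_2$, we have
\[
\mu=-\frac{\nu\ell_1'}{\det(\ell,\ell')},\qquad\mu'=\frac{\nu\ell_1}{\det(\ell,\ell')}.
\]
In a non-zero term, therefore, $|\ell_1|\asymp|\ell_1'|\asymp\sqrt N$, and $|z_2|=|\ell_1-\ell_1'|/\sqrt j\ll\sqrt N/P$. By \eqref{eq:tangent} and \eqref{eq:square},
\[
c=\ell_1^2-\Delta z_2^2,\qquad\ell_1=c(z_1+\alpha z_2),\qquad\ell_2=\alpha\ell_1-\Delta z_2/c.
\]
Thus $c\asymp c'\asymp N$, which forces $N\gg1$, and $\det(\ell,\ell')=\ell_1\ell_1'(\alpha'-\alpha)+O(1/P)$. Let $\iota,\iota'$ be the signs of $\ell_1,\ell_1'$. Up to factors $1+O(P^{-2})$, we obtain
\[
\frac{\sqrt j}{P}=\frac{|\zeta|}{\beta\beta'},\qquad W\mu=\frac{\iota\beta}{\zeta},\qquad W\mu'=-\frac{\iota'\beta'}{\zeta}.
\]
Also $Y(F,z)=Y(F)(1+O(1/P))$, by Lemma \ref{lem:conic}$(i)$.

Conversely, suppose that $c\asymp c'\asymp N$ and $|\zeta|\asymp1$. For each pair of signs, the equation
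\[
(\alpha-\alpha')z_2=\frac{\iota\sqrt{c+\Delta z_2^2}}{c}-\frac{\iota'\sqrt{c'+\Delta z_2^2}}{c'}
\]
has a solution $z_2\ll\sqrt N/P$, by the intermediate value theorem. This solution gives a point $z$ with these signs. There are at most four points, so each pair of signs occurs exactly once.

By Lemma \ref{lem:count}$(iii)$, $\tO(NP)$ pairs $(F,F')$ occur. This gives the trivial bound
\begin{equation}\label{eq:trivial}
V(P,\nu)\lap W^2N=P^2/\nu^2.
\end{equation}
The approximations above change each term by $O((T/P^2+1/P)W^2/P)$. Hence
\begin{multline*}
V(P,\nu)=\frac{W^2}{P}\sum_{\iota,\iota'}\ \sum_{\substack{(F,F')\in\cF^2/\Gamma_\infty\\ F\equiv F'\ (q)}}\lambda(Y(F))\lambda(Y(F'))\,\Psi_{\iota,\iota'}(\zeta,\beta,\beta')\,e\Big(-T\,\frac{\iota\beta-\iota'\beta'}{\zeta}\Big)\\
+\tO\Big(\frac{T+P}{\nu^2}\Big),
\end{multline*}
where $\Psi_{\iota,\iota'}$ has bounded derivatives and is supported on $|\zeta|\asymp\beta\asymp\beta'\asymp1$. The error term is $\tO(H/\nu^2)$. We split the forms into residue classes modulo $q$ and separate $\beta,\beta'$ in $\Psi_{\iota,\iota'}$ by Fourier series. The double sum is then a rapidly convergent combination of sums $\cB$ and of their conjugates.

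\emph{Step 4: conclusion.} We claim that $V(P,\nu)\lap H/\nu$. If $\nu\ge P^2/H$, this follows from \eqref{eq:trivial}. Otherwise
\[
P\ge H^{1/2}\ge Z,\qquad\nu\ll Q^2/H=Q/Z\le\delta,\qquad N\ge\frac{H}{\nu W^2}=\frac T\nu\gg\delta^{5/2},
\]
and $\kappa=Q/P\gg1$. So \eqref{eq:range} holds. Moreover $\delta^3/N\le\nu$ and $A=\nu^2W^2/P\le\nu^2\kappa$. In both cases of Proposition \ref{prop:bil} we thus have $\cB\lap\nu\kappa NZ$. Since
\[
\frac{W^2}{P}\,\nu\kappa NZ=\frac{\kappa PZ}{\nu}=\frac H\nu,
\]
the claim follows. Summation over $\nu\ll P/W$ proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weyl}]
We first show that every weight of frequency $T\le\delta^4$, with $U=1$ near $1$ if $T>Z$, satisfies
\begin{equation}\label{eq:piece}
S(w,1)=C\int w+\tO(X^{15/23}).
\end{equation}
For $T\le Z$ this follows from Propositions \ref{prop:cusp} and \ref{prop:L2} with $Y=TX^\eps$, since $39/64<15/23$. For $T>Z$, choose $Y=2^i\delta$ in $(\delta^{3/2},2\delta^{3/2}]$. Proposition \ref{prop:cusp} applies to $1-\lambda_Y$, and $(X/Y)^{3/4}\le X^{15/23}$. The function $\lambda_Y$ is a sum of $O(\log X)$ functions covered by Proposition \ref{prop:short}. This proves \eqref{eq:piece}.

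Let $\varphi$ be a real even Schwartz function, with $\widehat\varphi=1$ on $[-1,1]$ and $\widehat\varphi=0$ outside $[-2,2]$. Put $\Phi(x)=\int_x^\infty\varphi$ and $\psi(x)=\Phi(x)-\Phi(x/2)$. Then $\psi$ is a Schwartz function, and $\widehat\psi$ is supported in $1/2\le|\xi|\le2$. Let $T_1$ be the largest power of $2$ not exceeding $\delta^4$, and fix $U$ with $U=1$ near $1$. With $t=\sqrt c/R$ we have
\begin{multline*}
\mathbf 1_{c\le X}=\mathbf 1_{t\le1}(1-U(t))+U(t)\Phi(t-1)+\sum_{\substack{2\le T\le T_1\\ T=2^i}}U(t)\psi(T(t-1))\\
+O\Big(\frac{|U(t)|}{(1+T_1|t-1|)^2}\Big).
\end{multline*}
The last term contributes $\tO(X/T_1)=\tO(X^{15/23})$, both to the sum over the forms and to the integral over $c$. For $c\geq1$, the first two terms are a sum of $O(\log X)$ weights of frequency $1$, with $X$ replaced by numbers $O(X)$. We apply \eqref{eq:piece} to all the weights and add the results. The main terms combine to $CX+\tO(X^{15/23})$. This proves Theorem \ref{thm:weyl}, and with it Theorem \ref{thm:main}.
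\end{proof}

\end{document}
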